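\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
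\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\let\eps=\epsilon

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Generating tuples with prescribed Jordan forms]
{Classical groups admit generating tuples with prescribed Jordan forms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a classical group of large dimension $n$ over any finite field. We
show that any $k$ geometric conjugacy classes of $G$ whose supports add up to
at least $(2+\eps)n$ contain generators with product~$1$. In fact the number
of tuples with product~$1$ is asymptotically the expected one, and almost all
of them generate. By Scott's inequality the constant $2$ is best possible. As
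an application we obtain a conjecture of Garion and Penegini on Beauville
structures of prescribed type.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A connected Galois cover of the Riemann sphere with group $G$ and $k$ given
branch points is described by generators $x_1,\ldots,x_k$ of $G$ with
$x_1\cdots x_k=1$. The class of $x_i$ is the local monodromy at the $i$th
point, and the basic existence problem is to decide which classes can occur.

An \emph{unmixed Beauville structure} consists of two such triples, subject
to the condition that no non-trivial power of an entry of one is conjugate to
a power of an entry of the other. Guralnick and Malle \cite{GM} found such
structures in all non-abelian finite simple groups except $\mathfrak A_5$; see
also \cite{GLL,FMP}. For classical groups they mainly use regular semisimple
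classes, where a theorem of Gow \cite{Gow} supplies the triples, and choose
them so that hardly any maximal subgroup meets all three. In \cite[\S6]{GM}
they also treat general triples of regular semisimple classes when the field
is large. Here we solve the existence problem, up to a lower order term, for
elements of any Jordan form and over every finite field.

Throughout, $G$ is one of $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$,
$\Omega^{\pm}_n(q)$, or $\Omega_n(q)$ with $nq$ odd. Let $V$ be the natural
module and $\bar V$ its extension to an algebraic closure. Let $\bG$ be
$\GL(\bar V)$ in the first two cases, and the identity component of the group
of similitudes of $\bar V$ otherwise. A \emph{geometric class} of $G$ is a
non-empty intersection of $G$ with a conjugacy class of $\bG$. For $\SL_n(q)$
and $\SU_n(q)$ this just means prescribing the Jordan form. The
\emph{support} $\nu(x)$ is the codimension of the largest eigenspace of $x$
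on $\bar V$.

There is an obstruction, due to Scott \cite{Sc}. If $x_1,\ldots,x_k$ generate
$G$ and have product~$1$, and $\omega_1,\ldots,\omega_k$ are scalars with
product~$1$, then $\sum_i\operatorname{rank}(x_i-\omega_i)\ge2n$. So
$\sum_i\nu(x_i)\ge2n$ is necessary whenever the eigenvalues on the largest
eigenspaces have product~$1$, for instance for unipotent elements. Our main
result is a converse.

\begin{thm}\label{thm:main}
For $k\ge3$ and $\eps>0$ there are $n_0$ and $\gamma>0$ such that the
following holds for all $n\ge n_0$ and all $q$. Let $C_1,\ldots,C_k$ be
geometric classes of $G$ with
$$\nu(C_1)+\cdots+\nu(C_k)\ge(2+\eps)n,$$
and put $\Lambda=|C_1|\cdots|C_k|/|G|$.
\begin{enumerate}[\rm(a)]
\item The number of $(x_1,\ldots,x_k)\in C_1\times\cdots\times C_k$ with
 $x_1\cdots x_k=1$ differs from $\Lambda$ by at most $q^{-\gamma n}\Lambda$.
\item At most $q^{-\gamma n}\Lambda$ of these tuples fail to generate $G$.
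\end{enumerate}
In particular, there is a connected Galois cover of the sphere with group $G$
and local monodromy in $C_1,\ldots,C_k$.
\end{thm}

For example, three geometric classes all of whose eigenspaces have dimension
at most $0.33\,n$ always contain a generating triple with product~$1$, once
$n$ is large. Part~(a) is proved in Section~\ref{sec:const} and part~(b) in
Section~\ref{sec:max}. We do not separate the $G$-classes inside a geometric
class, and we say nothing about the range between $2n$ and $(2+\eps)n$.

Over the complex numbers, the existence of irreducible tuples is the
Deligne--Simpson problem, solved in \cite{CBS,CBH,Shu}. For finite classical
groups, the closest earlier results that we know concern homomorphisms from a
fixed Fuchsian group, so elements of bounded order: see
Lucchini--Tamburini--Wilson \cite{LTW} for Hurwitz groups, Liebeck--Shalev
\cite{LS05a} for genus at least~$2$, and Liebeck--Shalev--Tiep \cite{LST} and
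Larsen--Taylor--Tiep \cite{LTT} for generation and counting under restrictions
on the Fuchsian group and on $q$. For alternating groups and almost homogeneous
classes the analogue of Theorem~\ref{thm:main} is due to Liebeck and Shalev
\cite{LS04}.

Since the classes can be chosen at will, the Beauville condition is easy to
arrange. The \emph{type} of a triple is the list $(a_1,a_2,a_3)$ of the orders
of its entries; it is \emph{hyperbolic} if $\sum1/a_i<1$. The following was
conjectured by Garion and Penegini \cite[Conj.~1.7]{GP}.

\begin{cor}\label{cor:beau}
Given two hyperbolic types, every finite simple classical group of
sufficiently large rank has an unmixed Beauville structure with triples of
these types.
\end{cor}

Write $\chi(C)$ for the average of a class function $\chi$ over a set $C$. By
the formula of Frobenius, the number in Theorem~\ref{thm:main}(a) is
\begin{equation}\label{eq:frob}
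 \Lambda\sum_{\chi\in\Irr(G)}\chi(1)^{2-k}\chi(C_1)\cdots\chi(C_k).
\end{equation}
To estimate it we use the following bound, in which $a(C):=1-\nu(C)/n$.

\begin{thm}\label{thm:char}
Let $\eta>0$. If $n$ is large enough, then $|\chi(C)|\le\chi(1)^{a(C)+\eta}$
for all $q$, all $\chi\in\Irr(G)$ and all geometric classes $C$.
\end{thm}

Exponents of this strength were found by Bezrukavnikov--Liebeck--Shalev--Tiep
\cite{BLST} for elements whose centralizer lies in a split Levi subgroup, with
a constant depending on the rank. Bounds that are uniform in the rank, with
weaker exponents, are due to Guralnick--Larsen--Tiep \cite{GLT24} and
Larsen--Tiep \cite{LT}.

The main difficulty is part~(b). Our classes may meet maximal subgroups of
every kind, and the total number of tuples may be as small as $|G|^{1+\eps}$,
so the tuples in each large subgroup have to be counted rather precisely. The
hardest subgroups are those in which some $x_i$ induce field or graph
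automorphisms, possibly of order equal to the characteristic. For these we
enlarge the class to a set induced from a quasi-semisimple class, and then use
Deligne--Lusztig theory for disconnected groups.

Section~\ref{sec:jordan} collects some inequalities for Jordan forms.
Section~\ref{sec:bound} proves Theorem~\ref{thm:char}, and
Section~\ref{sec:disc} treats the outer cosets. Sections~\ref{sec:const}
and~\ref{sec:max} count tuples in $G$ and in its subgroups, and
Section~\ref{sec:beau} derives Corollary~\ref{cor:beau}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Jordan forms}\label{sec:jordan}

We fix $k$ and $\eps$ and take $n$ to be large. Implied constants never depend
on $q$ or on the classes. Let $p$ be the characteristic, $\FF$ the ground field
of $V$, and $F$ the Frobenius map of $\bG$. Then $\bG^F/G$ is abelian of order
at most $2(q+1)$, and $\bG$ has connected centre. Put $\kappa=1$ in the linear
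and unitary cases and $\kappa=\frac12$ otherwise, so that
$|G|=q^{\kappa n^2+O(n)}$.

We shall often use that all finite reductive groups of rank $O(n)$ have
$q^{O(n)}$ conjugacy classes, as has $G$ \cite{FG}; that non-trivial
irreducible characters of $G$ have degree at least $q^{n/3}$ \cite{LaSe}; and
that
\begin{equation}\label{eq:zeta}
 \sum_{\chi\in\Irr(G)}\chi(1)^{-\eta}\le2
\end{equation}
for fixed $\eta>0$ and large $n$ \cite[Thm.~1.2]{LS05b}.

A \emph{vector} is a finitely supported family of non-negative reals, and $|m|$
is its Euclidean norm. We write $m\prec m'$ if $m$ is a convex combination of
permutations of $m'$; on partitions this is the dominance order. To a linear
map $x$ we attach the vector $m(x)$ with entries
$$m_{\omega,j}=\dim\ker(x-\omega)^j-\dim\ker(x-\omega)^{j-1}
  \qquad(\omega\in\bar\FF_p,\ j\ge1).$$
For $x\in\bG$ its sum is $n$ and its largest entry is $n-\nu(x)$. Clearly
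$m(x\oplus y)=m(x)+m(y)$. If $x$ stabilizes a flag and induces $\bar x$ on the
associated graded space, then $m(x)\prec m(\bar x)$. In all characteristics
$\dim C_\bG(x)=\kappa|m(x)|^2+O(n)$, and $C_\bG(x)$ has $2^{O(n)}$ components,
see \cite{LiSe}. Hence a geometric class with vector $m$, and likewise a class
of $\bG^F$, has size $q^{\kappa(n^2-|m|^2)+O(n)}$.

For vectors $m,c$ with the same sum, a \emph{table} is a non-negative real
matrix $(t_{jr})$ with row sums $m$ and column sums $c$. Let $\tau(m,c)$ be
the minimum of $\sum t_{jr}^2$ over all tables.

\begin{lem}\label{lem:tau}
Let $m,m',c$ have sum $n$.
\begin{enumerate}[\rm(a)]
\item $\sqrt\tau$ is subadditive and homogeneous of degree one in the pair
 $(m,c)$, and $\tau$ is non-decreasing in each argument with respect to
 $\prec$.
\item $|m|^2-\tau(m,c)\le(\max m/n)(n^2-|c|^2)$.
\item $|\tau(m,c)-\tau(m',c)|\le n\sum_j|m_j-m'_j|$.
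\end{enumerate}
\end{lem}

\begin{proof}
Tables can be added, scaled and permuted, which gives (a). For (b) write
$t_{jr}=m_jp_{jr}$. By convexity,
$$\sum_jm_j^2\Big(1-\sum_rp_{jr}^2\Big)
 \le\max m\sum_jm_j\Big(1-\sum_rp_{jr}^2\Big)
 \le n\max m\Big(1-\sum_r\frac{c_r^2}{n^2}\Big).$$
For (c), move a total mass of $\frac12\sum|m_j-m_j'|$ within the columns of a
table.
\end{proof}

For $b\ge1$ and vectors $\mu_1,\ldots,\mu_l$ with the same sum, define
$$e_b(\mu_1,\ldots,\mu_l)=\sup_c\Big(b|c|^2-\sum_j\tau(\mu_j,c)\Big).$$
For classes $C_i$ as in Theorem~\ref{thm:main} put $m_i=m(C_i)$, $a_i=a(C_i)$
and $e=(k-2)n^2-\sum|m_i|^2$. Then $\Lambda=|G|q^{\kappa e+O(n)}$. The
hypothesis says that $\sum a_i\le k-2-\eps$, so
\begin{equation}\label{eq:budget}
 e\ge\eps n^2+\sum_i\big(n\max m_i-|m_i|^2\big)\ge\eps n^2.
\end{equation}
By Lemma~\ref{lem:tau}(b), every vector $c$ with sum $n$ satisfies
\begin{equation}\label{eq:fund}
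 (k-2)|c|^2-\sum_i\tau(m_i,c)\le e-\eps(n^2-|c|^2).
\end{equation}
This is a quantitative form of the familiar inequality for dimension vectors
in the fundamental region of a quiver; compare \cite{CB}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounds on character values}\label{sec:bound}

Here we prove Theorem~\ref{thm:char}. We begin with some facts on Weyl groups,
for which see \cite[Ch.~4]{Lu84}.

Let $\bT$ be a maximal torus of $\bG$, with root system $\Phi$ and Weyl group
$W$, and let $I$ be the set of its weights on $\bar V$. If $\kappa=\frac12$,
the form pairs each $i\in I$ with a weight $i'$. We only consider partitions
$\pi$ of $I$ which are stable under $i\mapsto i'$, a weight with $i=i'$ being
a block by itself. We write $\pi$ also for the vector of block sizes. The
differences $i-j$, with $i\ne j,j'$ in a common block, form a subsystem
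$\Phi_\pi$ with Weyl group $W_\pi$, and $|\Phi_\pi|=\kappa|\pi|^2+O(n)$. The
common refinement $\pi\wedge\rho$ of two partitions defines a table, so
\begin{equation}\label{eq:refine}
 |\Phi_{\pi\wedge\rho}|\ge\kappa\,\tau(\rho,\pi)-O(n).
\end{equation}

A reflection subgroup $W_1\le W$ is a product of groups of types $A$, $B$, $D$
acting on disjoint sets of coordinates. An irreducible $W_1$-module $E$ has a
label $(\alpha,\beta)$ for each factor, a pair of partitions with $\beta$ empty
in type $A$. The rows of these partitions define a partition $\row(E)$ of $I$:
a row of length $l$ gives one block of size $l$ if $\kappa=1$, two blocks of
size $l$ in type $A$ if $\kappa=\frac12$, and one block of size $2l$ in types
$B$ and $D$. The columns define $\col(E)$ in the same way. The usual
construction of $E$ shows:
\begin{enumerate}[(W1)]
\item $E$ contains the trivial character of $W_{\row(E)}$ and the sign
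 character of $W_{\col(E)}$. Its $b$-invariant satisfies
 $b(E)\le\frac\kappa2|\col(E)|^2+O(n)$.
\item In each factor, $E$ has fixed vectors under a parabolic subgroup which
 is a Young subgroup of shape $\alpha+\beta$. If it has fixed vectors under
 one of shape $\sigma$, then $\sigma\prec\alpha+\beta$.
\item Each family $\cF$ has a member $E_0$ with $\row(E_0)\prec\row(E)$ for all
 $E\in\cF$.
\end{enumerate}
For (W3), recall that the symbols in a family of type $B$ or $D$ have the same
entries $z_1\le z_2\le\cdots$. The rows arise by subtracting a rearrangement of
$0,0,1,1,2,2,\ldots$, and the increasing arrangement gives the least result in
the dominance order \cite[6.A.2]{MO}.

For an element $u$ of a connected reductive group, $\cB_u$ is the variety of
Borel subgroups containing $u$, and $d_u=\dim\cB_u$. The Weyl group acts on
$H^*(\cB_u)$, trivially in degree~$0$. Write $S^i$ for the $i$th symmetric
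power of the reflection representation on the cocharacters. The next lemma is
a numerical version of a theorem of Kato \cite{Ka}; we include a proof valid in
all characteristics.

\begin{lem}\label{lem:kato}
Let $u$ be a unipotent element of a connected reductive group $\bH$ with only
classical factors. Then $H^{2d_u-2i}(\cB_u)$ is isomorphic to a submodule of
$H^{2d_u}(\cB_u)\otimes S^i$.
\end{lem}

\begin{proof}
Let $W_\bH$ be the Weyl group, $r$ the rank, and
$M_E^i(u)=\Hom_{W_\bH}(E,H^{2i}(\cB_u))$. The component group $A(u)$ acts on
this space through an elementary abelian $2$-group. By \cite[Thm.~24.8]{Lu86},
the odd cohomology vanishes and every character of $A(u)$ occurring in
$H^*(\cB_u)$ occurs in the top degree. Moreover, if $q$ is a sufficiently
divisible power of $p$, the Green function attached to $E$ takes the value
$\sum_i\tr(g,M_E^i(u))q^i$ on the twist $u_g$ of $u$ by $g\in A(u)$. Also
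$$|C^\circ_\bH(u_g)^F|^{-1}=q^{-r-2d_u}\sum_j\tr(g,I^j(u))q^{-j},$$
where $I^*(u)$ is the algebra of Weyl group invariants of the reductive
quotient of $C_\bH^\circ(u)$. So the orthogonality relations for Green
functions read
\begin{multline*}
 \sum_{u}\sum_{i,i',j}
 \dim\big(M_E^i(u)\otimes M_{E'}^{i'}(u)\otimes I^j(u)\big)^{A(u)}
 q^{i+i'-j-2d_u}\\
 =\sum_l\dim(E\otimes E'\otimes S^l)^{W_\bH}q^{-l},
\end{multline*}
with $u$ running over the unipotent classes. This is an identity of power
series in $q^{-1}$ with non-negative terms. Keeping one term on the left gives
$$\dim\big(M_E^{d_u-l}(u)\otimes M_{E'}^{d_u}(u)\big)^{A(u)}
  \le\dim(E\otimes E'\otimes S^l)^{W_\bH}.$$
Now sum over the constituents $E'$ of $H^{2d_u}(\cB_u)$. The left side becomes
at least $\dim M_E^{d_u-l}(u)$.
\end{proof}

The top cohomology is multiplicity free, so it follows that
$\dim H^*(\cB_u)\le2^{O(n\log n)}$ when the rank is $O(n)$.

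\begin{lem}\label{lem:shape}
Let $x=su$ be the Jordan decomposition of $x\in\bG$, and form $\cB_u$ in
$\bH=C_\bG^\circ(s)$. If $E'$ is a constituent of $H^{2d_u}(\cB_u)$, then
$\tau(\col(E'),c)\ge\tau(m(x),c)-O(n)$ for all $c$.
\end{lem}

\begin{proof}
Decompose $W_\bH$ according to the eigenspaces of $s$. Let $\bL$ be a Levi
subgroup of $\bH$ whose Weyl group is the product of the Young subgroups of
shape $\alpha+\beta$ given by (W2). Let $\cP_u$ be the variety of those
conjugates of a parabolic subgroup with Levi subgroup $\bL$ which contain $u$.
We have $H^*(\cP_u)=H^*(\cB_u)^{W_\bL}$ by \cite{BM}, so $\dim\cP_u=d_u$. Hence
the surjection $\cB_u\to\cP_u$ has a finite fibre. That is, $u$ lies in one of
these parabolic subgroups and is regular modulo its unipotent radical.

So $x$ stabilizes a flag for which the Jordan blocks of $\bar x$ are the parts
of the partitions $\alpha+\beta$, each taken twice if $\kappa=\frac12$, and at
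most one further block of size~$1$. The columns of $\alpha+\beta$ are those of
$\alpha$ together with those of $\beta$. Thus $m(\bar x)$ is a permutation of
$\col(E')$, up to moving one unit. Apply Lemma~\ref{lem:tau}(a) and~(c).
\end{proof}

Suppose that $\bT$ is $F$-stable. As in \cite[\S5]{DL}, the characters of the
torus $\bT_v^F$ twisted by $v\in W$ correspond to the $vF$-fixed elements
$\lambda$ of $X(\bT)\otimes\ZZ_{(p)}/\ZZ$. Write $R_v(\lambda)$ for the
Deligne--Lusztig character. A given $\chi\in\Irr(\bG^F)$ occurs in
$R_v(\lambda)$ only for $\lambda$ in one $W$-orbit. Since the centre is
connected, the stabilizer $W_\lambda$ is the Weyl group of the roots on whose
coroots $\lambda$ vanishes. By \cite[Thm.~4.23]{Lu84}, $\chi$ belongs to a
family $\cF$ of $W_\lambda$, and the function
$w\mapsto\langle\chi,R_{wv}(\lambda)\rangle$ on $W_\lambda$ is a combination
of matrix coefficients of members of $\cF$.

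The Alvis--Curtis dual $\chi^*$ belongs to $\cF\otimes\sgn$. The degree
polynomial of $\chi$ has degree $\frac12|\Phi|$ minus the $a$-invariant of
that family, which is at most $b(E)$ for each member $E$. It is a power of $q$
times $O(n\log n)$ cyclotomic polynomials, divided by an integer $2^{O(n)}$.
Therefore
\begin{equation}\label{eq:deg}
 \chi(1)\ge q^{|\Phi|/2-b(E)-O(n\log n)}
 \quad\text{if $E$ lies in the family of $\chi^*$.}
\end{equation}

\begin{prop}\label{prop:table}
For each $\chi\in\Irr(\bG^F)$ there is a vector $c$ with sum $n$ such that
$$\chi(1)\ge q^{\frac\kappa2(n^2-|c|^2)-O(n\log n)}\quad\text{and}\quad
 |\chi(\bC^F)|\le q^{\frac\kappa2(|m|^2-\tau(m,c))+O(n\log n)}$$
for every $F$-stable class $\bC$ of $\bG$, where $m=m(\bC)$.
\end{prop}

\begin{proof}
Let $\cF$ be the family of $\chi$ and $c=\row(E_0)$ as in (W3). The first
inequality is \eqref{eq:deg} for $E_0\otimes\sgn$, combined with (W1).

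The characteristic function of $\bC^F$ is a combination of Deligne--Lusztig
characters \cite[Thm.~2.14]{Ge17}. So it suffices to bound the orthogonal
projection of $\chi$ on their span at each $x=su\in\bC^F$. Choose $\bT$ in
$\bH=C^\circ_\bG(s)$. By the character formula \cite[Thm.~4.2]{DL} the value in
question is
\begin{equation}\label{eq:unif}
 \frac1{|W_\bH|}\sum_\lambda\sum_v
 \langle\chi,R_v(\lambda)\rangle\,\theta_{v,\lambda}(s)\,Q_v^\bH(u).
\end{equation}
Here $v$ runs over the elements of $W_\bH$ such that $vF$ fixes $\lambda$, and
$\theta_{v,\lambda}$ is the corresponding character of $\bT_v^F$. By theorems
of Lusztig and Shoji, see \cite[\S2]{Ge20}, we have
$Q_v^\bH(u)=\sum_i\tr(vF,H^{2i}(\cB_u))$ for all $q$.

Fix $\lambda$, and let $W'$ be generated by the reflections in
$W_\bH\cap W_\lambda$. Represent $\lambda$ by a rational character and $s$ by a
rational cocharacter $\xi$. Then $\theta_{v,\lambda}(s)$ is determined by
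$\langle\lambda,(vF-1)\xi\rangle$ modulo $\ZZ$. Multiplying $v$ by the
reflection in a root $\alpha$ of $W'$ changes this by the integer
$\langle\alpha,vF\xi\rangle\langle\lambda,\alpha^\vee\rangle$. So
$\theta_{v,\lambda}(s)$ is constant on each coset $W'v$.

Suppose that $H^{2i}(\cB_u)$ contributes to the sum over such a coset. Then it
has a $W'$-constituent in common with some $E\in\cF$. By Lemma~\ref{lem:kato},
$E\otimes E'\otimes S^{d_u-i}$ has a $W'$-fixed vector for some constituent
$E'$ of $H^{2d_u}(\cB_u)$. By (W1) we may replace $E$ and $E'$ by the modules
induced from the trivial character of $W_{\row(E)}$ and the sign character of
$W_{\col(E')}$. Mackey's formula then gives conjugates $\pi$ of $\row(E)$ and
$\rho$ of $\col(E')$ such that the sign character of $W_{\pi\wedge\rho}\le W'$
occurs in $S^{d_u-i}$. This forces $d_u-i\ge\frac12|\Phi_{\pi\wedge\rho}|$.
Since $d_u=\frac\kappa2|m|^2+O(n)$, we deduce from \eqref{eq:refine}, (W3) and
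Lemma~\ref{lem:shape} that
$$i\le\tfrac\kappa2\big(|m|^2-\tau(m,c)\big)+O(n).$$
The eigenvalues of $vF$ on $H^{2i}(\cB_u)$ have absolute value at most $q^i$.
The number of terms in \eqref{eq:unif}, the multiplicities, and
$\dim H^*(\cB_u)$ are all at most $2^{O(n\log n)}$. The result follows.
\end{proof}

With Lemma~\ref{lem:tau}(b) this yields
\begin{equation}\label{eq:weak}
 |\chi(C)|\le\chi(1)^{a(C)}q^{O(n\log n)}
\end{equation}
for $\chi\in\Irr(\bG^F)$ and $C=\bC^F$. It also holds for $\chi\in\Irr(G)$ and
$C=\bC\cap G$. Indeed, $\chi(C)/\chi(1)=\tilde\chi(C)/\tilde\chi(1)$ for any
$\tilde\chi\in\Irr(\bG^F)$ above $\chi$; the sum of $\tilde\chi$ over $C$ is
the mean of the sums over $\bC^F$ of its twists by $\Irr(\bG^F/G)$; and
$|\bC^F|\le q^{O(n)}|C|$.

To remove the error term we use the tensor power method of \cite{GLT24},
together with the main theorem of that paper: for each $\eta>0$ there is
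$\delta_0>0$ such that $|\chi(g)|\le\chi(1)^{\eta/2}$ for all $\chi\in\Irr(G)$
whenever $|C_G(g)|\le|G|^{\delta_0}$.

\begin{lem}\label{lem:glt}
Let $\eta>0$ and $\delta=\delta_0/4$. Let $\varphi$ be a product of irreducible
characters of $G$ and $M\le G$, with $\varphi(1),|G:M|\le|G|^\delta$. For large
$n$ we have $\langle\varphi|_M,\varphi|_M\rangle\le2\varphi(1)^\eta$.
\end{lem}

\begin{proof}
The left side is the mean over $G$ of $|\varphi|^2\Ind_M^G(1)$. Elements with
$|C_G(g)|\le|G|^{\delta_0}$ contribute at most $\varphi(1)^\eta$. The others
form a proportion at most $q^{O(n)}|G|^{-4\delta}$ of $G$, so they contribute
less than~$1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Take $\delta$ as in Lemma~\ref{lem:glt} for $\eta/2$. By \eqref{eq:weak} we may
assume that $1<\chi(1)\le|G|^{\delta/4}$. Choose $r$ such that
$\varphi=(\chi\bar\chi)^r$ has degree between $|G|^{\delta/2}$ and
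$|G|^\delta$. Using convexity, and \eqref{eq:weak} for the constituents of
$\varphi$, we get
$$|\chi(C)|^{2r}\le\varphi(C)
 \le\langle\varphi,\varphi\rangle\,\varphi(1)^{a(C)}q^{O(n\log n)}
 \le\varphi(1)^{a(C)+\eta}.$$
Now take $2r$th roots.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Disconnected groups}\label{sec:disc}

In this section $t$ is a fixed prime and $n=td$. We suppose that $V$ is a free
module over an $\FF$-algebra $\EE$ which is either a field of degree $t$, or
$\FF\times\FF$ with $t=2$, and which is stable under taking adjoints. Let
$\bar V=\bar V_1\oplus\cdots\oplus\bar V_t$ be the decomposition into its
eigenspaces. If $p=2$ we exclude quadratic forms, and in the linear case every
element of $\GL(V)$ counts as an isometry. There are two cases.
\begin{enumerate}[(I)]
\item $\kappa=1$, or the $\bar V_r$ are non-degenerate. Let $\bK$ be the
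 product of the groups $\GL(\bar V_r)$, respectively of the connected
 similitude groups of the $\bar V_r$.
\item $\kappa=\frac12$, $t=2$ and the $\bar V_r$ are totally isotropic. Let
 $\bK=\GL(\bar V_1)$, acting by isometries.
\end{enumerate}
In both cases $K=\bK^F$ is a group to which Proposition~\ref{prop:table}
applies, with $d$ in place of $n$ and $q^{\kappa t}$ in place of $q^\kappa$.
Let $\tilde K=K.t$ be generated by $K$ and an isometry of $V$ which permutes
the $\bar V_r$ cyclically and whose $t$th power lies in $K$.

\begin{thm}\label{thm:outer}
Let $m$ be a vector with sum $n$, and $a=\max m/n$. There is a class function
$f\ge0$ on $\tilde K$, with $f(x)\ge1$ for all isometries $x\in\tilde K$ with
$m(x)=m$, such that for all $\psi\in\Irr(\tilde K)$
$$\Big|\sum_{g\in\tilde K}f(g)\psi(g)\Big|\le\psi(1)^a\,
 q^{\frac\kappa t\left(n^2-|m|^2+\frac12(n\max m-|m|^2)\right)+O(n^{3/2})}.$$
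\end{thm}

Let $x\in\tilde K\setminus K$ be an isometry and $\mu=m(x^t|\bar V_1)$. Then
$m(x)$ consists of the entries of $\mu$, each repeated $t$ times. This is also
true for $t=p$, where the sizes of the Jordan blocks get multiplied by $p$. We
first replace $x$ by a \emph{quasi-semisimple} element, one that normalizes a
Borel subgroup and a maximal torus in it.

\begin{lem}\label{lem:flag}
There is an $F$-stable parabolic subgroup $\bP=\bL\bU$ of $\bK$ normalized by
$x$, with $F$-stable Levi subgroup $\bL$, and an element $y\in x\bU^F$
normalizing $\bL$ and quasi-semisimple on it, with the following property. Let
$\mu'$ list the dimensions of the eigenspaces of $y^t$ on the factors of the
flag in $\bar V_1$ that defines $\bP$. Then
$$\max\mu'\le\max\mu+O(\sqrt n),\qquad
 |\mu|^2-|\mu'|^2\le\tfrac12\big(d\max\mu-|\mu|^2\big)+O(n^{3/2}).$$
\end{lem}

\begin{proof}
Let $\cA$ be the algebra generated by $\EE$ and $x$, and $z=x^t$. A flag of
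$\cA$-submodules of $V$, closed under $\perp$ if there is a form, defines an
$F$-stable parabolic subgroup normalized by $x$. Some $y\in x\bU^F$ normalizes
$\bL$, and it acts as $x$ does on the associated graded space. We construct a
flag with semisimple factors, working on one primary component of $z$ at a
time.

Consider the component of an irreducible polynomial $\phi$. There $\cA$ acts
through a cyclic algebra over the finite local ring $\FF[z]/(\phi^r)$, hence
through a full matrix algebra. So the component is a direct sum of uniserial
modules. Let $d_s$ of them have length $s$. The entries of $\mu$ belonging to a
root of $\phi$ are $\mu_j=\sum_{s\ge j}d_s$. If there is no form, or the
component is totally isotropic, we take its socle series, and the
perpendicular series on the dual component. This leaves the $\mu_j$ unchanged.

Otherwise the component is an orthogonal sum of modules $V(s)$, each a sum of
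$d_s$ uniserial modules of length $s$ \cite{QSS}. The kernels $Y_j$ of
$\phi(z)^j$ on $V(s)$ satisfy $Y_j^\perp=Y_{s-j}$. By Morita equivalence, a
non-degenerate invariant form on a semisimple isotypic $\cA$-module corresponds
to a form over a finite field, so it has a totally isotropic submodule of half
the length, up to $O(1)$. We use one of two rules for the whole component.
\begin{enumerate}[(A)]
\item For odd $s$, refine the middle factor of the series $(Y_j)$ by a maximal
 totally isotropic submodule and its perpendicular space.
\item For even $s$, replace the term $Y_{s/2}$ by $Y^\perp\subseteq Y$, where
 $Y/Y_{s/2}$ is a maximal totally isotropic submodule of $Y_{s/2+1}/Y_{s/2}$
 for the form $(v,\phi(z)w)$.
\end{enumerate}
Under either rule $\phi(z)$ annihilates all factors. Now add the flags of the
$V(s)$, matching the $i$th steps counted from either end, and matching the
self-dual middle factors. There are $O(\sqrt n)$ values of $s$. So, up to
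$O(\sqrt n)$ in each entry, rule~(A) replaces each pair $\mu_{2i-1},\mu_{2i}$ by
two copies of its mean, while rule~(B) keeps $\mu_1$ and does the same to each
pair $\mu_{2i},\mu_{2i+1}$. The sum of squares drops by
$\frac12\sum_{s\text{ odd}}d_s^2$ and $\frac12\sum_{s\text{ even}}d_s^2$
respectively. We choose the rule with the smaller loss. This loss is at most
$$\frac12\Big(\sum_{s\text{ odd}}d_s\Big)\Big(\sum_{s\text{ even}}d_s\Big)
 \le\frac12\sum_{r<s}(s-r)d_rd_s=\frac12\sum_j\mu_j(\mu_1-\mu_j).$$
Summing over all eigenvalues gives the two inequalities.

By construction $y^t$ is semisimple. This makes $y$ quasi-semisimple in
case~(I), and in case~(II) if $p\ne2$. In case~(II) with $p=2$, consider the
symmetric form $B(v,w)=(v,yw)$ on the $1$-eigenspace of $y^2$ in the middle
factor of $\bar V_1$. Then $y$ is quasi-semisimple unless $B$ is
non-alternating of even dimension. In that event the vector $w$ defined by
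$B(v,v)=B(v,w)^2$ for all $v$ is isotropic, and $B$ is alternating on
$w^\perp/\langle w\rangle$. We insert $\langle w\rangle$ and $w^\perp$ in the
flag. This refinement is canonical, so it keeps $\bP$ stable under $F$, and it
changes $\mu'$ by $O(1)$.
\end{proof}

The next lemma involves only the connected group $\bK$. It will replace the
classification of characters on the outer coset.

\begin{lem}\label{lem:cell}
Let $\bT\le\bB\le\bQ$ be an $F$-stable maximal torus, a Borel subgroup and a
parabolic subgroup of $\bK$, and $\bJ\ge\bT$ the Levi subgroup of $\bQ$. Let
$\lambda$ be fixed by $vF$ and vanish on the coroots of $\bJ$. Let $\cL$ be the
rank one local system defined by $\lambda$ on
$$X=\{h\bB\mid h^{-1}F(h)\in\bQ vF(\bB)\}.$$
Then the family of each constituent of each $K$-module $H_c^i(X,\cL)$ has a
member with non-zero $W_\bJ$-fixed vectors.
\end{lem}

\begin{proof}
The Kummer local system of $\lambda$ extends from $\bT$ to $\bQ$, and so defines
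a local system on $\bQ vF(\bB)$ which is equivariant for $\bQ$ up to this
twist. We obtain $\cL$ from it through the Lang map. The perverse composition
factors of its extension by zero are intersection complexes of $\bQ$-stable
closures of double cosets $\bB wF(\bB)$. So our constituent occurs in an
intersection cohomology group of the closure of the Deligne--Lusztig variety of
such a $w$, with coefficients given by $\lambda$. By \cite[Thm.~3.8]{Lu84}, each
of these groups is a combination of almost characters $R_E$, where
$E\in\Irr(W_\lambda)$ is not annihilated by the Kazhdan--Lusztig element
attached to $w$. Since the closure is $\bQ$-stable, that element is invariant
under $W_\bJ$, so $E$ has $W_\bJ$-fixed vectors. Finally, $R_E$ only involves
characters in the family of $E$ \cite[Thm.~4.23]{Lu84}.
\end{proof}

\begin{prop}\label{prop:qss}
Let $\tilde\chi\in\Irr(\tilde K)$ extend $\chi\in\Irr(K)$. In the situation of
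Lemma~\ref{lem:flag}, the trace $\tilde\chi^U(y)$ of $y$ on the
$\bU^F$-fixed vectors satisfies
$$|\tilde\chi^U(y)|\le\chi(1)^{\max\mu'/n}q^{O(n\log n)}.$$
\end{prop}

\begin{proof}
Let $\bS$ be an $F$-stable maximal torus of the reductive group
$\bH=C_\bL^\circ(y)$. Then $\bT=C_\bK(\bS)$ is a maximal torus of $\bK$. Let $I$
be the set of its $d$ weights on $\bar V_1$; in case~(II) we take for
$i\mapsto i'$ the involution induced by $y$. The notation of
Section~\ref{sec:bound} now applies to the restrictions to $\bS$ of the roots
$i-j$. The eigenspaces defining $\mu'$ give a partition $\rho$ of $I$, and
$\Phi_\rho$ consists of all but $O(n)$ of the roots of $\bH$.

By Digne--Michel \cite[\S6]{DM15}, the characteristic function of a
quasi-semisimple class is uniform. With the transitivity of Lusztig
restriction this gives
$$\tilde\chi^U(y)=\frac1{|W_\bH|}\sum_{v\in W_\bH}Q^\bH_v(1)\,
 \big({}^*\!R_{\bT_vy}^{\bK y}\tilde\chi\big)(y).$$
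We now apply the duality on the coset $Ky$ \cite[\S3]{DM94}, \cite[\S2]{DM15}.
It is the trace on the complex of \cite{DL82}, so it takes $\tilde\chi$ to an
extension of $\chi^*$, up to a root of unity. By the Mackey formula for tori
\cite[Thm.~4.5]{DM94}, \cite[\S2]{DM15}, it commutes with Lusztig restriction to
$\bT_vy$ up to the sign $\pm\sgn(v)$. Decomposing the cohomology under $\bT_v^F$
we obtain
\begin{equation}\label{eq:twisted}
 |\tilde\chi^U(y)|=\frac1{|W_\bH|}\Big|\sum_\lambda\sum_v\sum_i
 \sgn(v)\,f_\lambda(v)\,\tr\big(vF,H^{2i}(\cB^\bH)\big)\Big|.
\end{equation}
Here $\cB^\bH$ is the flag variety of $\bH$, the elements $\lambda$ lie in one
orbit and are fixed by $y$ and $vF$, and $f_\lambda(v)$ is the scalar product on
$Ky$ of the extension of $\chi^*$ with the $\lambda$-part of the cohomology of
the Deligne--Lusztig variety of $v$, on which $y$ acts by conjugation. By the
norm formula \cite[\S2]{DM15} we have $|f_\lambda(v)|\le2^{O(n\log n)}$. So it
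is enough to show that $q^i\le\chi(1)^{\max\mu'/n}q^{O(n\log n)}$ whenever the
sum over $v$ for given $\lambda$ and $i$ is non-zero.

The coordinates of $\lambda$ define a partition $\pi$ of $I$, such that
$i-j\in\Phi_\pi$ precisely when $\lambda$ vanishes on the coroot of $i-j$. Put
$W'=W_{\rho\wedge\pi}$. Some coset $W'v$ contributes to \eqref{eq:twisted}. So
there is a $W'$-constituent $E$ of $H^{2i}(\cB^\bH)$ such that
$\sum_{w\in W'}f_\lambda(wv)w$ acts non-trivially on $E\otimes\sgn$. By
Lemma~\ref{lem:kato} for $u=1$ and (W1),
$$i\le\tfrac\kappa2\big(|\mu'|^2-|\row(E)|^2\big)+O(n).$$
Within each block of $\rho\wedge\pi$, list the sizes of the blocks of $\row(E)$
in decreasing order. Add these lists over each block of $\pi$, and let $c$ be
the concatenation of the sums. Then $\row(E)$ is a table with row sums $\rho$
and column sums $c$. Lemma~\ref{lem:tau}(b) gives
\begin{equation}\label{eq:ibound}
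 i\le\frac{\max\mu'}{n}\cdot\frac{\kappa t}2\big(d^2-|c|^2\big)+O(n).
\end{equation}

It remains to bound $\chi(1)$ from below. By (W2), $E\otimes\sgn$ has fixed
vectors under a product $W''\le W'$ of Young subgroups, with shapes
$\alpha^T+\beta^T$ where $(\alpha,\beta)$ are the labels of $E$. The fixed
vectors of the conjugates of $W''$ span the module. So, after conjugating $W''$
and changing $v$ within its coset, we have
\begin{equation}\label{eq:nonzero}
 \sum_{w\in W''}f_\lambda(wv)\ne0.
\end{equation}
Let $\bJ$ be the centralizer in $\bK$ of the subtorus of $\bS$ on which the
roots of $W''$ vanish. Then $W_\bJ$ is a product of $t$ copies of $W''$,
permuted cyclically by $y$, and $\lambda$ vanishes on the coroots of $\bJ$.
Cocharacters of $\bS$ give $y$-stable subgroups $\bB\le\bQ$ as in
Lemma~\ref{lem:cell}, so that $y$ acts on $X$ and $\cL$. We normalize the action
to be trivial on the stalk at a representative $\dot v\in\bH$. It is then trivial
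on all stalks over the connected set $(\bJ\cap\bH)\dot v$, which $y$ fixes
pointwise.

Now $X$ is the disjoint union of the Deligne--Lusztig varieties of the $wv$ with
$w\in W_\bJ$, and the $y$-stable ones are those with $w\in W''$. Hence
\eqref{eq:nonzero} is the scalar product on $Ky$ of the extension of $\chi^*$
with $H_c^*(X,\cL)$. In particular $\chi^*$ occurs in some $H_c^j(X,\cL)$. By
Lemma~\ref{lem:cell} its family contains a module $E_1$ with $W_\bJ$-fixed
vectors.

On each factor of $W_\lambda$, the transposed shape of $W_\bJ$ is the
corresponding part of $c$, with the same doubling conventions as for $\col$.
This holds because transposition exchanges sums and unions of partitions. So
(W2) and (W1) give $b(E_1)\le\frac{\kappa t}2|c|^2+O(n)$. In case~(I) the factor
$t$ counts the direct factors of $\bK$, while in case~(II) we have
$\bK=\GL_d$ and $\kappa t=1$. Finally \eqref{eq:deg}, applied to $\bK$, shows
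that
$$\chi(1)\ge q^{\frac{\kappa t}2(d^2-|c|^2)-O(n\log n)}.$$
Together with \eqref{eq:ibound} this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:outer}]
As $\tilde K$ has $q^{O(n)}$ classes, we may treat them separately and add the
resulting functions.

On $K$ we take the characteristic function of the isometries with vector $m$.
They form a union of sets $D=\bC^F$ with $\bC$ a class of $\bK$. If $\mu$ is the
vector of $D$ on $\bar V_1$, then $m$ is a sum of $t$ permutations of $\mu$, so
$m\prec t\mu$. Let $\chi\in\Irr(K)$, with vector $c$ as in
Proposition~\ref{prop:table}. Up to $O(n\log n)$, Lemma~\ref{lem:tau} gives
\begin{align*}
 \log_q\big(|D|\,|\chi(D)|\big)
 &\le\tfrac\kappa t\big(n^2-\tfrac12|t\mu|^2-\tfrac12\tau(t\mu,tc)\big)\\
 &\le\tfrac\kappa t\big(n^2-|m|^2+\tfrac a2(n^2-|tc|^2)\big)
 \le\tfrac\kappa t(n^2-|m|^2)+a\log_q\chi(1).
\end{align*}
This suffices, since $\psi|_K$ has at most $t$ constituents.

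For $x\notin K$ apply Lemma~\ref{lem:flag}, and let $f(g)$ be the number of
cosets $h\bP^F$ in $K$ with $g^h\in y^{\bL^F}\bU^F$. Then $f\ge1$ on the class of
$x$. Characters induced from $K$ vanish on the support of $f$. For the others,
$$\sum_gf(g)\tilde\chi(g)=|K:C_{\bL^F}(y)|\,\tilde\chi^U(y)
 =q^{\frac\kappa t(n^2-t|\mu'|^2)+O(n)}\,\tilde\chi^U(y).$$
Since $|m|^2=t|\mu|^2$ and $\max m=\max\mu$, the bound follows from
Lemma~\ref{lem:flag} and Proposition~\ref{prop:qss}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Structure constants}\label{sec:const}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Apply Theorem~\ref{thm:char} with $\eta=\eps/2k$. The term of $\chi\ne1$ in
\eqref{eq:frob} is at most $\chi(1)^{-\eps/2}\le q^{-\eps n/12}\chi(1)^{-\eps/4}$
in absolute value. Now use \eqref{eq:zeta}.
\end{proof}

In subgroups the condition on supports may fail, and we need an upper bound
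which is valid for all classes.

\begin{prop}\label{prop:upper}
Let $K$ be $\GL_d(q_1)$ or $\GU_d(q_1)$, with $\kappa_1=1$, or the full
similitude group of a symplectic or orthogonal space of dimension $d$ over
$\FF_{q_1}$, with $\kappa_1=\frac12$. Let $d\le n$. Let $\Gamma$ be the
fundamental group of a fixed surface of genus $h$ with $l\ge1$ punctures, where
$b=2h+l-2\ge1$. Then the number of homomorphisms $\Gamma\to K$ whose local
monodromies have given vectors $\mu_1,\ldots,\mu_l$ is at most
$$|K|\,q_1^{\kappa_1e_b(\mu_1,\ldots,\mu_l)+O(n\log n)}.$$
\end{prop}

\begin{proof}
Suppose first that $K$ is not orthogonal of even dimension, so that
Proposition~\ref{prop:table} applies. For sets $D_j=\bC_j^F$ the number of
homomorphisms is
$$|K|^{2h-1}\prod_j|D_j|\sum_{\chi\in\Irr(K)}\chi(1)^{-b}\prod_j\chi(D_j).$$
The term of a character with vector $c$ is at most
$|K|q_1^{\kappa_1\Delta+O(n\log n)}$, where
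$$\Delta=\frac12\Big(bd^2-\sum_j|\mu_j|^2\Big)
 +\frac12\Big(b|c|^2-\sum_j\tau(\mu_j,c)\Big)\le e_b(\mu_1,\ldots,\mu_l).$$
There are $q_1^{O(n)}$ characters and choices of the $D_j$.

In the remaining case we use that $\Gamma$ is free. Add to each homomorphism an
action on a hyperbolic plane with the same multipliers and Dickson invariants.
The sum lies in the connected similitude group in dimension $d+2$. This
changes $|K|$ by a factor $q_1^{O(n)}$, and $e_b$ by $O(n)$ according to
Lemma~\ref{lem:tau}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Maximal subgroups}\label{sec:max}

Here we prove Theorem~\ref{thm:main}(b). A \emph{solution} is a tuple in
$C_1\times\cdots\times C_k$ with product~$1$, and $N_M$ is the number of
solutions in a subgroup $M$. A quantity is \emph{negligible} if it is at most
$q^{-\gamma n}\Lambda$ for some $\gamma>0$ depending only on $k$ and $\eps$. By
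\cite{GLT12}, $G$ has $O(n^6+n\log\log q)$ classes of maximal subgroups, and it
has $O(n)$ orbits on totally singular and non-degenerate subspaces. So we may
deal with one conjugacy class of such subgroups at a time.

Let $U$ be a normal subgroup of $M\le G$, and let $N_{M,U}$ count the tuples in
$\prod(C_i\cap M)$ with product in $U$. The Frobenius formula in $M/U$, together
with Frobenius reciprocity, gives
\begin{equation}\label{eq:ind}
 \frac{|G:M|\,N_{M,U}}{|U|}=\Lambda\sum_{\psi\in\Irr(M/U)}
 \Psi(1)^{2-k}\Psi(C_1)\cdots\Psi(C_k),\qquad\Psi=\Ind_M^G\psi.
\end{equation}
Let $\ell(\Psi)$ be the number of irreducible constituents of $\Psi$, counted
with multiplicity. When it is small, \eqref{eq:ind} can be estimated with no
knowledge of the characters of $M$.

\begin{prop}\label{prop:small}
There is $\delta_1>0$ such that the number of solutions lying in a proper
subgroup of index at most $|G|^{\delta_1}$ is negligible.
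\end{prop}

\begin{proof}
Let $\eta=\eps/10k$, take $\delta$ from Lemma~\ref{lem:glt}, and put
$\delta_1=\delta\eta$. Let $M$ be maximal of index at most $|G|^{\delta_1}$, and
let $R\ge|G:M|$. If $\chi\in\Irr(G)$ has degree at most $R$, then
$\langle\chi|_M,\chi|_M\rangle\le2R^\eta$. This is Lemma~\ref{lem:glt} if
$R\le|G|^\delta$, and follows from the trivial bound $|G:M|$ otherwise. By
\eqref{eq:zeta} there are at most $2R^\eta$ such $\chi$. Hence
$$\sum_{\psi:\ \Psi(1)\le R}\ell(\Psi)\le4R^{2\eta}.$$
In particular $|\Psi(C_i)|\le4\Psi(1)^{a_i+3\eta}$ by Theorem~\ref{thm:char}. So
the terms of \eqref{eq:ind}, for $U=1$, are at most $4^k\Psi(1)^{-\eps+3k\eta}$.
Summing over dyadic ranges of $\Psi(1)$ we find
$|G:M|N_M=O(\Lambda|G:M|^{-\eps/2})$. This is negligible, as
$|G:M|\ge q^{n/3}$.
\end{proof}

For even $q$ this disposes of the orthogonal subgroups of symplectic groups, and
of the stabilizers of non-singular $1$-spaces in orthogonal groups.

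\begin{prop}\label{prop:red}
The number of solutions generating a reducible subgroup is negligible.
\end{prop}

\begin{proof}
Let $H$ be the group generated by the tuple and $X$ an irreducible submodule. By
Proposition~\ref{prop:small} we may assume that the stabilizer $M$ of $X$ has
index greater than $|G|^{\delta_1}$. If there is a form, $X$ is then
non-degenerate or totally singular.

Let $X$ be non-degenerate of dimension $d$. Then
$|G:M|=q^{2\kappa d(n-d)+O(n)}$. Fix the vectors $\mu_i,\mu_i'$ of $x_i$ on $X$
and $X^\perp$; there are $q^{O(n)}$ choices. Placing tables side by side shows
that $\tau(m_i,(c,c'))\le\tau(\mu_i,c)+\tau(\mu_i',c')$. So \eqref{eq:fund}
gives
$$e_{k-2}(\mu_1,\ldots,\mu_k)+e_{k-2}(\mu'_1,\ldots,\mu'_k)\le e-2\eps d(n-d).$$
By Proposition~\ref{prop:upper}, $|G:M|N_M\le\Lambda|G:M|^{-\eps}q^{O(n\log n)}$,
which is negligible.

In the remaining case $M$ is parabolic. Let $U$ be its unipotent radical. By
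Harish-Chandra theory $\ell(\Psi)\le|W|$ for $\psi\in\Irr(M/U)$. So
\eqref{eq:weak} shows that \eqref{eq:ind} is at most
$\Lambda|G:M|^{-\eps}q^{O(n\log n)}$. It now suffices to prove the following.
If $(x_i)$ has product in $U$ and generates a group $H$ which is irreducible on
$X$, then the proportion of $(u_i)\in U^k$ with $x_1^{u_1}\cdots x_k^{u_k}=1$ is
at most $q^{O(n)}/|U|$.

If $A$ is an abelian normal subgroup centralized by $x_1\cdots x_k$, then
conjugating the $x_i$ by independent random elements of $A$ multiplies their
product by a uniformly distributed element of $[A,H]$. We apply this first to
$U/Z$ and then to $Z$, where $Z$ is the central subgroup of $U$ acting trivially
on $X^\perp$, and $Z=1$ in the linear case. We need $|A/[A,H]|\le q^{O(n)}$ for
both.

Now $U/Z$ has the form $\Hom(Y,X)$ with $\dim Y\le n$. Its coinvariants are dual
to $\Hom_H(X,Y)$, of dimension at most $n$ because $X$ is irreducible. The group
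$Z$ consists of symmetric, alternating or skew-hermitian tensors over $X$. By
symmetrization it has a subgroup of index at most $q^n$ which is a quotient of
$\Hom(V/X^\perp,X)$, so the same argument applies.
\end{proof}

\begin{prop}\label{prop:irr}
The number of solutions generating a proper irreducible subgroup is negligible.
\end{prop}

\begin{proof}
Let $M$ be an irreducible maximal subgroup of index greater than
$|G|^{\delta_1}$. We have $|G:M|N_M\le|G||M|^{k-2}$, while
$\Lambda\ge|G|^{1+\eps}q^{-O(n)}$. So we may assume that $|M|>|G|^{\eps/k}$. By
the theorems of Aschbacher \cite{As} and Liebeck \cite{Li}, and the orders of
the geometric subgroups in \cite[Ch.~4]{KL}, one of the following holds, with
$t\ge2$ bounded in terms of $k$ and $\eps$.
\begin{enumerate}
\item $M$ permutes the summands of a decomposition
 $V=V_1\oplus\cdots\oplus V_t$, which are non-degenerate, isometric and mutually
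 orthogonal if there is a form.
\item $M$ stabilizes a tensor decomposition $V=V_1\otimes V_2$ with
 $\dim V_1=t$.
\item $M$ is a subfield subgroup, or $G$ is linear and $M$ preserves a form up
 to scalars.
\item $M$ normalizes a field extension of prime degree $t$, or $t=2$ and $M$
 stabilizes a pair of complementary totally singular subspaces.
\end{enumerate}
In each case we show that the number of solutions in $M$ which generate an
irreducible subgroup is at most $|M|q^{\frac34\kappa e+O(n^{3/2})}$. This is
enough, since $\Lambda=|G|q^{\kappa e+O(n)}$ and $e\ge\eps n^2$.

(1) Let $K$ be the isometry group of $V_1$. Fix the transitive action of the
tuple on the summands. It defines a connected cover of degree $t$ of the sphere
with $k$ punctures. The fundamental group $\Gamma$ of the cover has
$b=t(k-2)$, and its punctures correspond to the cycles $\sigma$ of the $x_i$. A
tuple in $K\wr\mathfrak S_t$ with this action is determined by a homomorphism
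$\Gamma\to K$ and $t-1$ elements of $K$. Let $\mu_\sigma$ be the vector at the
puncture $\sigma$, and $l_\sigma$ the length of the cycle. On the summands in
$\sigma$, the vector of $x_i$ is $\mu_\sigma$ with each entry repeated
$l_\sigma$ times. Repeating the rows of a table in the same way, and using
Lemma~\ref{lem:tau}(a), we get
$$\tau(m_i,tc)\le\Big(\sum_\sigma\sqrt{l_\sigma\tau(\mu_\sigma,c)}\Big)^2
 \le t\sum_\sigma\tau(\mu_\sigma,c),$$
with $\sigma$ running over the cycles of $x_i$. By \eqref{eq:fund} this implies
$e_b((\mu_\sigma))\le e/t$. Now apply Proposition~\ref{prop:upper}.

(2) Write $x_i=z_i\otimes y_i$ with similitudes $z_i,y_i$, in such a way that
$y_1\cdots y_k=1$. There are $q^{O(1)}$ choices for the $z_i$. Making $z_i$
triangular shows that $m_i\prec t\mu_i$, where $\mu_i=m(y_i)$. So
$\tau(m_i,tc)\le t^2\tau(\mu_i,c)$, and
$e_{k-2}(\mu_1,\ldots,\mu_k)\le e/t^2$ by \eqref{eq:fund}. Apply
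Proposition~\ref{prop:upper} to the similitude group of $V_2$, for which
$\kappa_1=\kappa$.

(3) Modulo scalars, $M$ lies in a group $K$ as in Proposition~\ref{prop:upper}
with $d=n$, $q_1^{\kappa_1}\le q^{\kappa/2}$ and $|K|\le|M|q^{O(1)}$. Scalars only
permute the entries of the $m_i$, and $e_{k-2}(m_1,\ldots,m_k)\le e$ by
\eqref{eq:fund}. The claim follows.

(4) We first arrange that the tuple lies in a group $\tilde K$ as in
Section~\ref{sec:disc}. This is automatic unless $G$ is orthogonal. If $q$ is
even we regard $G$ as a subgroup of $\Sp(V)$. If $q$ is odd, only case~(I) needs
attention. The group $\bM$ of isometries of $\bar V$ acting on the summands
$\bar V_r$ through the cyclic group of order $t$ then has component group
$2\wr t$. Let $\bM'$ be the corresponding group for an orthogonal plane over
$\FF_{q^t}$, of the type for which $F$ acts in the same way on the two component
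groups. By Lang's theorem each of our tuples has the same image in $2\wr t$ as
some tuple in $\bM'^F$ with product~$1$. The direct sum of the two lies in
$\SO_{d+2}\wr t$, as required. This changes $n$ and the $\max m_i$ by $O(1)$ and
the $|m_i|^2$ by $O(n)$, which is harmless.

Let $f_i$ be the function attached to $m_i$ by Theorem~\ref{thm:outer}. The
number of tuples is at most
$$\frac1{|\tilde K|}\sum_{\psi\in\Irr(\tilde K)}\psi(1)^{2-k}
 \prod_i\sum_gf_i(g)\psi(g).$$
We have $\sum a_i\le k-2$, and $\sum(n\max m_i-|m_i|^2)\le e$ by
\eqref{eq:budget}. Both $\tilde K$ and $M$ have order $q^{\kappa n^2/t+O(n)}$. So
the sum is at most $|M|q^{\frac{3\kappa e}{2t}+O(n^{3/2})}$, and $t\ge2$.
\end{proof}

Propositions~\ref{prop:red} and~\ref{prop:irr} together complete the proof of
Theorem~\ref{thm:main}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Beauville structures}\label{sec:beau}

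We separate the two triples by the size of their fixed spaces, as Garion and
Penegini \cite{GP} did for alternating groups.

\begin{proof}[Proof of Corollary~\ref{cor:beau}]
Every simple classical group of large rank has the form $G/Z(G)$. Let the types
be $(o_1,o_2,o_3)$ and $(o_4,o_5,o_6)$, and put $L=o_1\cdots o_6$ and
$r=\lfloor n/2\rfloor-1$. Then $G$ contains the alternating group
$\mathfrak A_r$, acting on $V$ as two copies of the permutation module plus a
trivial module. For $1\le j\le6$ let $y_j\in\mathfrak A_r$ be a product of
disjoint $o_j$-cycles which moves exactly
$$s_j=2L\big(\lfloor r/2L\rfloor-j\big)$$
points, and let $C_j$ be its geometric class. An element of $C_j$ has order
$o_j$, and a power of it of order $o>1$ has support $2s_j(1-1/o)$. In
particular its order in $G/Z(G)$ is also $o_j$, and
$\nu(C_j)=(1-1/o_j)n+O(1)$.

The reciprocals in a hyperbolic type sum to at most $41/42$. So for large $n$,
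Theorem~\ref{thm:main} applies with $\eps=1/43$ to $(C_1,C_2,C_3)$ and to
$(C_4,C_5,C_6)$, and yields two generating triples with product~$1$. Suppose that
non-trivial powers of elements of $C_i$ and $C_j$ are conjugate in $G/Z(G)$. Then
they have the same order and the same support, whence $s_i=s_j$ and $i=j$. Thus
the images of the two triples form an unmixed Beauville structure.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
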